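\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}
\usepackage{fullpage}
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{propn}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\DeclareMathOperator{\SLE}{SLE}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\dd}{\mathbf d}
\newcommand{\eps}{\varepsilon}

\title{An invariance principle for SLE by conformal welding}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that conformal welding commutes with scaling limits. If two random measures on the circle converge in law to independent Gaussian multiplicative chaos measures with parameter $\gamma\in(0,2)$, and satisfy a uniform Dini condition at typical points, then their welding curves converge uniformly to an $\SLE_{\gamma^2}$-type loop. As a consequence, $\SLE_\kappa$ is a scaling limit of random matrices for every $\kappa\in(0,4)$: the characteristic polynomials of two circular $\beta$-ensembles, raised in modulus to the power $s$, weld to $\SLE_{2s^2/\beta}$. The proof rests on a deterministic estimate that asks for no regularity of the approximating curves. It also shows that the loop depends H\"older continuously on its two boundary length measures in $H^{-1/2}$, and this Sobolev index is optimal.
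\end{abstract}
\maketitle

\section{Introduction}

By a theorem of Sheffield \cite{She16}, conformally welding two independent $\gamma$-Liouville quantum gravity (LQG) surfaces along their boundary lengths produces a Schramm--Loewner evolution $\SLE_\kappa$ with $\kappa=\gamma^2$. These boundary lengths are Gaussian multiplicative chaos (GMC) measures. Underlying the theorem is the fact that an SLE curve on an LQG surface has the same quantum length from its left and from its right. Powell and Sep\'ulveda \cite{PS24} gave a direct proof of this fact. They fix the curve, approximate the two lengths, and identify the common limit with a chaos measure on the Minkowski content of the curve.

This article concerns the opposite order of operations. Quantum length is defined only as a limit, and the same GMC measures are limits of many concrete objects, from exponentials of smooth fields to characteristic polynomials of random matrices \cite{Web15,NSW20,LN24}. Such objects can be welded by classical methods before any limit is taken. Do the resulting curves converge to SLE? This is what one needs to know in order to obtain SLE from a finite model by welding. For metric gluing at $\gamma=\sqrt{8/3}$, the corresponding statement is the theorem of Gwynne and Miller on self-avoiding walk \cite{GM21}.

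The difficulty is that welding is not continuous. The classical theory \cite{LV73} handles uniformly quasisymmetric families of homeomorphisms, whereas the welding homeomorphism of SLE is not quasisymmetric. Outside that class, Bishop \cite{Bis07} showed that an arbitrarily small perturbation of the homeomorphism can change the curve completely. The analytic approach to random welding, due to Astala, Jones, Kupiainen and Saksman \cite{AJKS11} and extended to two chaos measures with small parameters in \cite{KuMS23,BK23}, approximates by truncating the Beltrami coefficient of the limiting object. It requires multiscale estimates around every boundary point, which are proved using the Gaussian structure. To our knowledge, convergence to SLE of the weldings of approximating measures has not been established in any example, even for the smooth isometric weldings of \cite{VW20} applied to a truncated free field.

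We answer the question for all $\gamma\in(0,2)$, under one condition on the approximating measures at a \emph{typical} point. The condition follows from a single moment bound, and it cannot simply be dropped. No independence, Markov property or Gaussian structure is required of the approximations. Their equicontinuity, which is the hard step in the works just cited, comes out as a conclusion.

\subsection{Results}\label{ss:results}
Let $\D$ be the unit disc, $\T=\partial\D$ and $\D^*=\hat\C\setminus\overline\D$. We call $(f,g)$ an \emph{admissible pair} if $f:\D\to\C$ and $g:\D^*\to\hat\C$ are univalent with disjoint images, $f(0)=0$, and $g(z)=z+O(1)$ as $z\to\infty$. The distance between two such pairs is
\[
\dd\big((f,g),(\tilde f,\tilde g)\big):=\sup_{|z|<1}|f(z)-\tilde f(z)|+\sup_{1<|z|<\infty}|g(z)-\tilde g(z)|.
\]

\begin{defn}\label{d:welding}
Let $x^+,x^-:\R/\Z\to\T$ be Borel maps. An admissible pair $(f,g)$ is a \emph{welding} of $(x^+,x^-)$ if its two images are the complementary components of a Jordan curve and
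\begin{equation}\label{e:weld}
f(x^+(t))=g(x^-(t))=:\eta(t)
\end{equation}
for all $t$. It is a \emph{weak welding} if, for Lebesgue almost every $t$, the two sides of \eqref{e:weld} exist as radial limits and agree.
\end{defn}

Nothing is assumed about the shape of the images in a weak welding. The notion is a variant of Hamilton's generalised welding \cite{Ham91}.

For a probability measure $\mu$ on $\T$ and $t\in[0,1)$, let $x_\mu(t)$ be the point at $\mu$-length $t$ from $1$. That is, $x_\mu(t)=e^{i\theta}$ for the infimum of those $\theta\ge0$ with $\mu(\{e^{iu}:0\le u\le\theta\})>t$. Given $\mu^\pm$ and $\Theta\in\R/\Z$, a (weak) welding of $(\mu^+,\mu^-,\Theta)$ means one of
\[
x^+:=x_{\mu^+},\qquad x^-:=x_{\mu^-}(\cdot+\Theta).
\]

Now fix $\gamma\in(0,2)$ and $\kappa=\gamma^2$. Let $\nu=e^{\gamma h/2}$ be the GMC measure of the Gaussian field $h$ on $\T$ with covariance $-2\log|\xi-\zeta|$. Take two independent copies $\mu^\pm$ of $\nu/\nu(\T)$, and an independent uniform $\Theta$. Then $(\mu^+,\mu^-,\Theta)$ almost surely has a unique welding $(f,g)$. Its curve $\eta$ is parametrised by normalised quantum length, and its shape has a law equivalent to that of the $\SLE_\kappa$ loop (Theorem \ref{T:sle}). We call $(f,g,\eta)$ the \emph{$\SLE_\kappa$ welding}.

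Write $d(\xi,\zeta)$ for arc distance on $\T$ and $B(\xi,y)$ for the corresponding open ball. For $r\in(0,1]$ set
\begin{equation}\label{e:omega}
U_r^\mu(\xi):=\int_0^r\mu(B(\xi,y))\,\frac{dy}y,\qquad \omega_r(\mu):=\int_\T \big(1\wedge U^\mu_r\big)\,d\mu .
\end{equation}
Thus $\omega_r(\mu)$ is small when $\mu$ satisfies a Dini condition below scale $r$ at most of its own points. Our main result is the following.

\begin{thm}\label{T:main}
Let $\gamma\in(0,2)$, and let $(\mu_N^+,\mu_N^-)$ be pairs of random probability measures on $\T$ converging in law, for the weak topology, to $(\mu^+,\mu^-)$. Assume that
\begin{equation}\tag{$\mathcal D$}\label{D}
\lim_{r\to0}\limsup_{N\to\infty}\E\big(\omega_r(\mu_N^+)+\omega_r(\mu_N^-)\big)=0.
\end{equation}
Let $\Theta$ be uniform and independent of these measures, and let $(f_N,g_N)$ be any welding of $(\mu_N^+,\mu_N^-,\Theta)$, with curve $\eta_N$. Then $(f_N,g_N,\eta_N)$ converges in law to the $\SLE_{\gamma^2}$ welding, for the distance $\dd$ on the maps and the uniform distance on the curves.
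\end{thm}

The maps converge uniformly up to the boundary. Hence any area measures on the two discs that converge jointly with the boundary lengths also converge after welding. So if two independent sequences of surfaces converge after uniformisation to LQG discs, and \eqref{D} holds, then the glued surfaces converge to the welded LQG surface decorated by its SLE loop.

Our main application is to random matrices. The circular $\beta$-ensemble (C$\beta$E) of size $N$ is the law of $(\lambda_1,\dots,\lambda_N)\in\T^N$ with density proportional to $\prod_{j<k}|\lambda_j-\lambda_k|^\beta$. For $\beta=2$ these are the eigenvalues of a Haar distributed unitary matrix. The characteristic polynomial is $P_N(z)=\prod_j(z-\lambda_j)$.

\begin{thm}\label{T:rmt}
Let $\beta>0$ and $0<s<\sqrt{2\beta}$. Let $P_N^\pm$ be the characteristic polynomials of two independent C$\beta$E of size $N$, and let $\mu_N^\pm$ be the probability measures on $\T$ with densities proportional to $|P_N^\pm|^s$. Let $\Theta$ be independent and uniform. Then $(\mu_N^+,\mu_N^-,\Theta)$ has a unique welding, and it converges in law, in the sense of Theorem \ref{T:main}, to the $\SLE_\kappa$ welding with
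\[
\kappa=2s^2/\beta .
\]
\end{thm}

For two Haar unitary matrices, the density $|P_N|^{\sqrt\kappa}$ therefore gives $\SLE_\kappa$ for each $\kappa\in(0,4)$. For $\beta>2$, the trigonometric polynomial $|P_N|^2$ gives $\kappa=8/\beta$. The same relation appears when Dyson's Brownian motion drives multiple SLE \cite{Car03}, although no Loewner chain enters the present construction. We also show that the analytic curves obtained by truncating the Fourier series of the two fields converge almost surely (Corollary \ref{C:fourier}).

The proof is quantitative. For a signed measure $\sigma$ of total mass zero, let $\|\sigma\|^2_{H^{-1/2}}:=\sum_{n\neq0}|\hat\sigma(n)|^2/|n|$, which is a multiple of its logarithmic energy.

\begin{thm}\label{T:holder}
Let $\gamma\in(0,2)$, and let $(f,g)$ be the welding of $(\mu^+,\mu^-,\Theta)$. Almost surely there exist $C,c>0$ such that, for all probability measures $\tilde\mu^\pm$ on $\T$ and every weak welding $(\tilde f,\tilde g)$ of $(\tilde\mu^+,\tilde\mu^-,\Theta)$,
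\[
\dd\big((f,g),(\tilde f,\tilde g)\big)\le C\big(\|\tilde\mu^+-\mu^+\|_{H^{-1/2}}+\|\tilde\mu^--\mu^-\|_{H^{-1/2}}\big)^c .
\]
\end{thm}

Continuity fails in $H^{-a}$ for every $a>1/2$; see Remark \ref{r:sharp}. The case $\tilde\mu^\pm=\mu^\pm$ is a converse to the equality of left and right quantum lengths. Namely, if two disjoint conformal embeddings of the discs match quantum length almost everywhere, then they are the two sides of the SLE loop. The usual uniqueness statement, which comes from the removability theorem of Jones and Smirnov \cite{JS00}, assumes that the embeddings fit together continuously.

All three theorems are deduced from the deterministic Theorem \ref{T:stability}, which applies to any H\"older welding. In particular Theorem \ref{T:main} holds, with the same proof, when the limit is one of the random weldings of \cite{AJKS11} or \cite{KuMS23}. We do not treat the critical case $\kappa=4$. There the welding exists and is unique \cite{HP21,KMS22}, but its conformal maps are not H\"older continuous.

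\subsection{Idea of proof}\label{ss:idea}
We compare an arbitrary weak welding $(\tilde f,\tilde g)$ with the limiting welding $(f,g)$, and use the regularity of the latter only. Consider the function equal to $\tilde f\circ f^{-1}$ inside $\eta$ and to $\tilde g\circ g^{-1}$ outside. We want to show that it is close to the identity.
\begin{enumerate}
\item Admissible pairs have bounded Dirichlet energy, because their energy is an area. A form of Beurling's estimate on radial images \cite{Beu40} then shows, under the Dini condition, that the function has a small jump across $\eta$ in $L^1$ of quantum length.
\item The function can be recovered from its two Cauchy integrals along $\eta$, one taken from each side. The curve is not rectifiable, so each integral has to be defined in the conformal coordinate of its own side. The main step is to approximate both, with a polynomial error, by Riemann sums over the \emph{same} intervals of quantum length. This is in the spirit of Young's integral \cite{You36}. It replaces the invariance of $\oint u\,dv$ on $H^{1/2}$ under quasisymmetric changes of variable \cite{NS95}, which is not available here.
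\item By (1) the two Riemann sums nearly cancel. So $(\tilde f,\tilde g)$ is close to $(f,g)$ away from the circle.
\item Finally, we surround each point of the seam by a small loop that crosses the seam at two typical points. Injectivity of $\tilde f$ and $\tilde g$ then extends the estimate up to the boundary.
\end{enumerate}

Section \ref{s:prelim} collects the results that we quote. Section \ref{s:riemann} deals with point (2), and Section \ref{s:stability} with the other three points and with Theorem \ref{T:holder}. Theorem \ref{T:main} is proved in Section \ref{s:random}, and Theorem \ref{T:rmt} in Section \ref{s:rmt}.

\section{Preliminaries}\label{s:prelim}

\subsection{Univalent functions}\label{ss:univalent}
We write $|A|$ for the length of an arc $A\subset\T$, and
\[
[u]_A^2:=\int_A\int_A\frac{|u(\xi)-u(\zeta)|^2}{d(\xi,\zeta)^2}\,|d\xi|\,|d\zeta|,\qquad [u]:=[u]_\T .
\]
Then $[u]^2$ is comparable to $\sum_n|n||\hat u(n)|^2$. Similarly, for $\delta\in(0,1/2)$,
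\begin{equation}\label{e:gagliardo}
\|u\|^2_{H^{1/2-\delta}}:=\sum_n(1+|n|)^{1-2\delta}|\hat u(n)|^2\asymp\int_\T|u|^2+\int_\T\int_\T\frac{|u(\xi)-u(\zeta)|^2}{d(\xi,\zeta)^{2-2\delta}}\,|d\xi|\,|d\zeta| .
\end{equation}

Let $(f,g)$ be admissible, with $g(z)=z+b_0+\sum_{n\ge1}b_nz^{-n}$. The area theorem gives $\sum n|b_n|^2\le1$, and the set omitted by $g$ has area at most $\pi$ and lies within distance $2$ of $b_0$ \cite[Chapter 1]{Pom75}. This set contains $f(\D)\ni0$. Applying the same facts to $g(a\,\cdot)/a$ for $a>1$, we find
\begin{equation}\label{e:apriori}
|f|\le4,\qquad |g(z)|\le2+2|z|,\qquad \int_\D|f'|^2+\int_{1<|z|<3}|g'|^2\le C,\qquad [f(a\,\cdot)]+[g(a^{-1}\cdot)]\le C
\end{equation}
for $a\in[1/2,1]$, with $C$ universal. By Cauchy's estimate, $|f'|$ and $|g'|$ are at most $C/y$ at distance $y\le 3/2$ from $\T$. By the maximum principle applied to $g-\tilde g$, the distance $\dd$ is bounded by a universal constant.

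\begin{defn}\label{d:regular}
A welding $(f,g)$ of $(x^+,x^-)$ is \emph{regular} if $x^\pm$ are orientation preserving homeomorphisms and, for some $\alpha\in(0,1]$, the maps $f|_{\overline\D}$, $g|_{\{1\le|z|\le2\}}$, $x^\pm$ and $(x^\pm)^{-1}$ are all $\alpha$-H\"older.
\end{defn}

For a regular welding, the images $\mu^\pm$ of Lebesgue measure under $x^\pm$ satisfy
\begin{equation}\label{e:frostman}
\mu^\pm(A)\le C|A|^\alpha\qquad\text{for every arc }A.
\end{equation}
We use the following theorem of Smith and Stegenga \cite{SS91}: if $\phi$ is univalent and H\"older continuous on $\D$, then $\int_\D|\phi'|^2(1-|z|)^{-2\delta}<\infty$ for some $\delta>0$. They state it as exponential integrability of the quasihyperbolic distance on $\phi(\D)$. Apply it to $f$ and to $1/g(1/z)$, and expand in power series. For a regular welding we obtain $\delta\in(0,1/2)$ such that
\begin{equation}\label{e:SS}
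\sum_{n\in\Z}|n|^{1+2\delta}\big(|\hat f(n)|^2+|\hat g(n)|^2\big)<\infty .
\end{equation}

\subsection{Gaussian multiplicative chaos and the SLE loop}\label{ss:gmc}
Let $A_k,B_k$ be independent standard Gaussians, and set
\begin{equation}\label{e:hN}
h_N(e^{i\theta}):=\sum_{k=1}^N\sqrt{2/k}\,(A_k\cos k\theta+B_k\sin k\theta),\qquad \nu_N(d\theta):=e^{\frac\gamma2h_N-\frac{\gamma^2}8\E(h_N^2)}\,\frac{d\theta}{2\pi}.
\end{equation}
For $\gamma\in(0,2)$ the martingale $\nu_N$ converges almost surely to the GMC measure $\nu$, and $\nu_N=\E(\nu\mid h_N)$. For $1<p<4/\gamma^2$ and every arc $A$,
\begin{equation}\label{e:moment}
\E\big(\nu(A)^p\big)\le C|A|^{1+\vartheta},\qquad\vartheta=(p-1)(1-\gamma^2p/4)>0.
\end{equation}
Almost surely $\nu(\T)\in(0,\infty)$, and the distribution function of $\nu$ is H\"older continuous with H\"older continuous inverse. See \cite[Chapter 3]{BP25} and \cite[Section 3]{AJKS11} for these facts.

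\begin{thm}\label{T:sle}
Let $\gamma\in(0,2)$, and let $(\mu^+,\mu^-,\Theta)$ be as in Section \ref{ss:results}. Almost surely this triple has a unique welding, and the welding is regular. Up to rotation and scaling, the law of its curve is mutually absolutely continuous with respect to the $\SLE_{\gamma^2}$ loop measure of \cite{Zha21}, restricted to loops separating $0$ from $\infty$.
\end{thm}

Existence, uniqueness and the description of the law are the loop version of Sheffield's theorem \cite{She16,AHS23,ACSW24}. For this formulation see \cite{FS25} and \cite[Corollary 1.6]{BJ25}. The H\"older continuity of $f$ and $g$ is a local property of the curve. It is inherited from chordal $\SLE_\kappa$, $\kappa<4$, for which it is \cite[Theorem 5.2]{RS05}. The required properties of $x^\pm$ were recalled above.

\subsection{Circular $\beta$-ensembles}\label{ss:cbe}
We need two results. The first is due to Webb \cite{Web15} and Nikula, Saksman and Webb \cite{NSW20} for $\beta=2$, and to Lambert and Najnudel \cite{LN24} in general.

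\begin{thm}\label{T:cbegmc}
For $\beta>0$ and $0<s<\sqrt{2\beta}$, the measure $|P_N(e^{i\theta})|^s/\E(|P_N(1)|^s)\,\frac{d\theta}{2\pi}$ converges in law, for the weak topology, to $\nu$ with $\gamma=s\sqrt{2/\beta}$.
\end{thm}

The second is the Killip--Nenciu model \cite{KN04}, with its coefficients in the reversed order of \cite{KS09}; see \cite{CMN18} for this form. Let $(\mathsf a_k)_{k\ge0}$ be independent and rotationally invariant, with $|\mathsf a_k|^2\sim\mathrm{Beta}(1,\beta(k+1)/2)$, and let $\mathsf u$ be independent and uniform on $\T$. Starting from $\Phi_0=\Phi_0^*=1$, define
\begin{equation}\label{e:szego}
\Phi_{k+1}=z\Phi_k-\bar{\mathsf a}_k\Phi_k^*,\qquad\Phi_{k+1}^*=\Phi_k^*-\mathsf a_kz\Phi_k .
\end{equation}
Then $|\Phi_k|=|\Phi_k^*|>0$ on $\T$, and for each $N$ we have, as random functions on $\T$,
\begin{equation}\label{e:KN}
|P_N|\overset{(d)}=|\Phi_{N-1}^*-\mathsf uz\Phi_{N-1}| .
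\end{equation}

\section{Riemann sums along a welding curve}\label{s:riemann}

In this section and the next, $(f,g)$ is a fixed regular welding of $(x^+,x^-)$ with curve $\eta$, and $\alpha,\delta$ are as in Section \ref{ss:univalent}. Constants may depend on this welding, but on nothing else.

For $u\in H^{1/2-\delta}(\T)$ we define the integral of $u$ along each side of the curve by
\[
I^+(u):=\lim_{a\uparrow1}\oint_\T u(z)\,af'(az)\,dz,\qquad I^-(u):=\lim_{a\downarrow1}\oint_\T u(z)\,ag'(az)\,dz .
\]
By Parseval's identity, the first integral equals $2\pi i\sum_nna^n\hat f(n)\hat u(-n)$, and likewise for the second. So \eqref{e:SS} and Cauchy--Schwarz show that the limits exist, and that
\begin{equation}\label{e:dual}
|I^\pm(u)|\le C\|u\|_{H^{1/2-\delta}} .
\end{equation}
Indicators of arcs belong to $H^{1/2-\delta}$. Since $f$ and $g$ are continuous up to $\T$, we have
\begin{equation}\label{e:indicator}
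I^\pm\big(\1_{x^\pm([t,t'))}\big)=\eta(t')-\eta(t),\qquad 0\le t<t'\le1 .
\end{equation}
The next result says that both integrals can be computed in the common parameter $t$.

\begin{propn}\label{p:riemann}
Let $u\in C(\T)$ with $[u]<\infty$, and let $n\ge2$. Set $c_j^\pm:=n\int_{(j-1)/n}^{j/n}u(x^\pm(t))\,dt$. Then
\[
\Big|I^\pm(u)-\sum_{j=1}^nc_j^\pm\Big(\eta\big(\tfrac jn\big)-\eta\big(\tfrac{j-1}n\big)\Big)\Big|\le Cn^{-\alpha\delta/2}\,[u].
\]
\end{propn}

The $c_j^\pm$ are averages against measures that may be singular. The following lemma controls such averages. We write $u_A$ for the Lebesgue average of $u$ on $A$.

\begin{lemma}\label{l:poincare}
Let $m$ be a probability measure on a half-open arc $A$. Let $m_l$ be the largest mass of one of the $2^l$ half-open arcs obtained by cutting $A$ into equal parts. Then for $u\in C(\T)$,
\[
\int_A|u-u_A|^2\,dm\le C\,[u]_A^2\,\sup_{l\ge1}l^2m_l ,
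\]
with $C$ universal.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{p:riemann} assuming Lemma \ref{l:poincare}]
We drop the superscript $\pm$. Set $A_j=x([\frac{j-1}n,\frac jn))$, so that $|A_j|\le Cn^{-\alpha}$, and let $v=u-\sum_jc_j\1_{A_j}$. By \eqref{e:dual} and \eqref{e:indicator}, it is enough to show that
\begin{equation}\label{e:vnorm}
\|v\|_{H^{1/2-\delta}}^2\le C(\log n)^2n^{-2\alpha\delta}[u]^2 .
\end{equation}
We split the double integral in \eqref{e:gagliardo} according to whether $\xi$ and $\zeta$ lie in the same arc $A_j$. If they do not, we use $|v(\xi)-v(\zeta)|^2\le2|v(\xi)|^2+2|v(\zeta)|^2$ and integrate out one variable. This gives
\begin{equation}\label{e:split}
\|v\|_{H^{1/2-\delta}}^2\le C\sum_{j=1}^n\Big(|A_j|^{2\delta}[u]_{A_j}^2+\int_{A_j}|u(\xi)-c_j|^2\,d(\xi,\partial A_j)^{2\delta-1}\,|d\xi|\Big).
\end{equation}
The weight $d(\xi,\partial A_j)^{2\delta-1}$ has total mass at most $C|A_j|^{2\delta}$, and after normalisation it satisfies $m_l\le C2^{-2\delta l}$. By Lemma \ref{l:poincare}, the last integral in \eqref{e:split} is therefore at most
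\[
C|A_j|^{2\delta}\big([u]_{A_j}^2+|c_j-u_{A_j}|^2\big).
\]
Next, $c_j$ is the average of $u$ for the probability measure $n\mu|_{A_j}$. By \eqref{e:frostman}, this measure has $m_l\le\min(1,Cn2^{-\alpha l})$. A second application of the lemma gives $|c_j-u_{A_j}|^2\le C(\log n)^2[u]_{A_j}^2$. Since $\sum_j[u]_{A_j}^2\le[u]^2$, we obtain \eqref{e:vnorm}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:poincare}]
For a dyadic subarc $J$ of $A$ of level $l\ge1$, let $\hat J$ be its parent and $\Delta_J=|u_J-u_{\hat J}|$. Jensen's inequality gives $\Delta_J^2\le2|\hat J|^{-2}\int_{\hat J}\int_{\hat J}|u(\xi)-u(\zeta)|^2$. The sum of $|\hat J|^{-2}$ over the dyadic arcs containing both $\xi$ and $\zeta$ is at most $Cd(\xi,\zeta)^{-2}$. Hence $\sum_J\Delta_J^2\le C[u]_A^2$.

Let $J_l(\xi)$ be the arc of level $l$ containing $\xi$. As $u$ is continuous,
\[
|u(\xi)-u_A|^2\le\Big(\sum_{l\ge1}\Delta_{J_l(\xi)}\Big)^2\le\frac{\pi^2}6\sum_{l\ge1}l^2\Delta_{J_l(\xi)}^2
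\]
for every $\xi\in A$. Integrating against $m$ completes the proof.
\end{proof}

\section{Stability of conformal welding}\label{s:stability}

We can now state the deterministic result behind all our theorems.

\begin{thm}\label{T:stability}
Let $(f,g)$ be a regular welding of $(x^+,x^-)$. There exist $C,c>0$ with the following property. Let $\tilde x^\pm:\R/\Z\to\T$ be Borel maps, let $\tilde\mu^\pm$ be the images of Lebesgue measure under them, and set $W:=\max_\pm\sup_td(\tilde x^\pm(t),x^\pm(t))$. Then for every weak welding $(\tilde f,\tilde g)$ of $(\tilde x^+,\tilde x^-)$ and every $r\in(0,1]$,
\[
\dd\big((f,g),(\tilde f,\tilde g)\big)\le C\eps^c,\qquad\text{where }\ \eps:=r+\omega_r(\tilde\mu^+)^{1/2}+\omega_r(\tilde\mu^-)^{1/2}+W/r .
\]
\end{thm}

Since $\dd$ is bounded, we may assume throughout that $\eps$ is smaller than any given constant. In particular $W\le\eps r\le r$.

\subsection{The jump across the curve}\label{ss:jump}
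For $\xi\in\T$ and $r\in(0,1]$, consider the lengths of the radial images
\[
R_r^+(\xi):=\int_0^{r/30}|\tilde f'((1-y)\xi)|\,dy,\qquad R_r^-(\xi):=\int_0^{r/30}|\tilde g'((1+y)\xi)|\,dy .
\]

\begin{lemma}\label{l:radial}
For any admissible pair $(\tilde f,\tilde g)$, any probability measure $\sigma$ on $\T$ and any $r\in(0,1]$,
\[
\int_\T\big(1\wedge R_r^\pm\big)\,d\sigma\le C\,\omega_r(\sigma)^{1/2},
\]
with $C$ universal.
\end{lemma}

\begin{proof}
We treat $R_r^+$, the other case being identical. Let $l_0$ be the least integer with $4\pi2^{-l_0}\le r$, so that $2^{-l_0}\ge r/30$. For a dyadic arc $J$ of $\T$ of length $2\pi2^{-l}$, with $l\ge l_0$, put
\[
M_J:=2^{-l}\sup\big\{|\tilde f'((1-y)\xi)|:\xi\in J,\ 2^{-l-1}\le y\le2^{-l}\big\}.
\]
The $2^{-l-2}$-neighbourhoods of the boxes appearing here lie in $\D$ and have bounded overlap. So the mean value inequality and \eqref{e:apriori} give $\sum_JM_J^2\le C$. Writing $J_l(\xi)$ for the arc of level $l$ that contains $\xi$, we have
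\[
R_r^+(\xi)\le\sum_{l\ge l_0}M_{J_l(\xi)},\qquad\sum_{l\ge l_0}\sigma(J_l(\xi))\le\frac1{\log2}\,U_r^\sigma(\xi).
\]
The second bound holds because $J_l(\xi)\subset B(\xi,y)$ for $2\pi2^{-l}<y\le4\pi2^{-l}$.

Let $G=\{U_r^\sigma\le1\}$. Then $\sigma(G^c)\le\omega_r(\sigma)\le\omega_r(\sigma)^{1/2}$, and
\[
\int_GR_r^+\,d\sigma\le\sum_JM_J\,\sigma(J\cap G)\le C\Big(\sum_J\sigma(J\cap G)^2\Big)^{1/2}\le C\Big(\int_GU_r^\sigma\,d\sigma\Big)^{1/2}\le C\omega_r(\sigma)^{1/2}.\qedhere
\]
\end{proof}

Set $\rho=r/30$, and define
\[
\tilde f_\rho(z):=\tilde f((1-\rho)z),\qquad\tilde g_\rho(z):=\tilde g((1+\rho)z).
\]
These maps are holomorphic across $\T$. On $\T$ they are bounded by a constant and $C/r$-Lipschitz. As $(\tilde f,\tilde g)$ is a weak welding, for almost every $t$ we have
\[
|\tilde f_\rho(\tilde x^+(t))-\tilde g_\rho(\tilde x^-(t))|\le C\wedge\big(R_r^+(\tilde x^+(t))+R_r^-(\tilde x^-(t))\big).
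\]
We integrate this in $t$ using Lemma \ref{l:radial}, and then replace $\tilde x^\pm$ by $x^\pm$ at a cost of $CW/r$. The result is
\begin{equation}\label{e:jump}
\int_0^1|\tilde f_\rho(x^+(t))-\tilde g_\rho(x^-(t))|\,dt\le C\eps .
\end{equation}

\subsection{The estimate away from the circle}\label{ss:interior}

\begin{propn}\label{p:interior}
Let $c_1=\alpha\delta/4$. For $y\in(0,1/2)$,
\[
\sup_{|z|\le1-y}|\tilde f(z)-f(z)|+\sup_{1+y\le|z|<\infty}|\tilde g(z)-g(z)|\le Cy^{-4}\eps^{c_1}.
\]
\end{propn}

\begin{proof}
Let $\Omega=f(\D)$ and $\Omega^*=g(\D^*)$. Define $F=\tilde f_\rho\circ f^{-1}$ on $\Omega$ and $F=\tilde g_\rho\circ g^{-1}$ on $\Omega^*$. Then $F(0)=0$, and for some $b\in\C$ we have $F(w)=(1+\rho)w+b+O(1/w)$ at infinity.

Fix $w\notin\eta$ with $|w|\le10$, and let $D=1\wedge\dist(w,\eta)$. Set
\[
u^+:=\frac{\tilde f_\rho}{f-w},\qquad u^-:=\frac{\tilde g_\rho}{g-w}.
\]
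These functions are meromorphic on $\D$ and $\D^*$ respectively, and continuous up to $\T$. We apply the residue theorem to the integrals that define $I^\pm(u^\pm)$, and then let $a\to1$. This gives
\[
\frac{I^+(u^+)}{2\pi i}=F(w)\1_{w\in\Omega},\qquad\frac{I^-(u^-)}{2\pi i}=(1+\rho)w+b-F(w)\1_{w\in\Omega^*}.
\]
In the second identity, $(1+\rho)w+b$ is the integral of $F(\zeta)/(2\pi i(\zeta-w))$ over a large contour. Subtracting, we find on both sides of the curve that
\begin{equation}\label{e:cauchy}
F(w)-(1+\rho)w-b=\frac{I^+(u^+)-I^-(u^-)}{2\pi i}.
\end{equation}

For $\xi,\zeta\in\T$,
\[
|u^+(\xi)-u^+(\zeta)|\le D^{-1}|\tilde f_\rho(\xi)-\tilde f_\rho(\zeta)|+CD^{-2}|f(\xi)-f(\zeta)|,
\]
and similarly for $u^-$. So $[u^\pm]\le CD^{-2}$ by \eqref{e:apriori}. Moreover, \eqref{e:weld} shows that the two denominators agree along the curve, so that
\[
u^+(x^+(t))-u^-(x^-(t))=\frac{\tilde f_\rho(x^+(t))-\tilde g_\rho(x^-(t))}{\eta(t)-w}.
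\]
By \eqref{e:jump}, this has integral at most $C\eps/D$ in absolute value. Hence the Riemann sums of Proposition \ref{p:riemann} for $I^+(u^+)$ and $I^-(u^-)$ differ by at most $Cn\eps/D$. Taking $n=\lceil\eps^{-1/2}\rceil$ in that proposition, we get from \eqref{e:cauchy}
\[
|F(w)-(1+\rho)w-b|\le CD^{-2}\big(n^{-\alpha\delta/2}+n\eps\big)\le CD^{-2}\eps^{c_1}.
\]
The choice $w=0$ shows that $|b|\le C\eps^{c_1}$. As $\rho\le\eps$, we conclude that $|F(w)-w|\le CD^{-2}\eps^{c_1}$.

It remains to return to the disc. If $|z|\le1-y$, Koebe's distortion and quarter theorems give $\dist(f(z),\eta)\ge y^2/C$. Therefore
\[
|\tilde f(z)-f(z)|\le|\tilde f(z)-\tilde f_\rho(z)|+|F(f(z))-f(z)|\le C\rho/y+Cy^{-4}\eps^{c_1}.
\]
The same argument applies to $g$ on $\{1+y\le|z|\le2\}$. The maximum principle extends the bound to $|z|\ge2$, since $\tilde g-g$ is holomorphic at infinity.
\end{proof}

\subsection{The estimate up to the circle}\label{ss:boundary}

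\begin{proof}[Proof of Theorem \ref{T:stability}]
Take $y=\eps^{c_1/5}$ and $\tau=y^{\alpha/4}$. By Proposition \ref{p:interior},
\begin{equation}\label{e:closey}
|\tilde f-f|\le Cy\ \text{ on }\{|z|\le1-y\},\qquad|\tilde g-g|\le Cy\ \text{ on }\{|z|\ge1+y\}.
\end{equation}

We first find many points with short radial images. For $y'\ge r\ge W$, \eqref{e:frostman} gives
\[
\tilde\mu^\pm(B(\xi,y'))\le\mu^\pm(B(\xi,y'+W))\le C(y')^\alpha .
\]
Since $r\le y$, it follows that $\omega_{30y}(\tilde\mu^\pm)\le\omega_r(\tilde\mu^\pm)+Cy^\alpha\le C\tau^4$. Call $t$ \emph{good} if the radial limits of $\tilde f$ at $\tilde x^+(t)$ and of $\tilde g$ at $\tilde x^-(t)$ agree, and
\[
R_{30y}^+(\tilde x^+(t))+R_{30y}^-(\tilde x^-(t))\le\tau .
\]
By Lemma \ref{l:radial} and Markov's inequality, the remaining $t$ have measure at most $C\tau$. So for some constant $K$, every interval of length $K\tau$ contains a good point.

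Fix $t_0\in\R/\Z$, and choose good points $t_1\in[t_0-2K\tau,t_0-K\tau]$ and $t_2\in[t_0+K\tau,t_0+2K\tau]$. By regularity, the distance from $x^\pm(t_0)$ to each of $x^\pm(t_1)$ and $x^\pm(t_2)$ lies between $y^{1/4}/C$ and $C\tau^\alpha$. Now $W\le\eps^2$ is much smaller than $y^{1/4}$. So the open counterclockwise arc $A^\pm$ from $\tilde x^\pm(t_1)$ to $\tilde x^\pm(t_2)$ contains $x^\pm(t_0)$ and has length at most $C\tau^\alpha$. Define the boxes
\[
V^+:=\{a\xi:\xi\in A^+,\ 1-y<a<1\},\qquad V^-:=\{a\xi:\xi\in A^-,\ 1<a<1+y\}.
\]
The arcs $\tilde f(\partial V^+\cap\D)$ and $\tilde g(\partial V^-\cap\D^*)$ are rectifiable and have the same endpoints, because $t_1$ and $t_2$ are good. Together they form a closed curve $\Gamma$. Its four radial pieces have length at most $\tau$. By \eqref{e:closey} and the H\"older continuity of $f$ and $g$, its two circular pieces lie within $C\tau^{\alpha^2}$ of $\eta(t_0)$. Hence $\Gamma$ is contained in a disc $\mathcal B$ with centre $\eta(t_0)$ and radius $C\tau^{\alpha^2}$. As $\eps$ is small, $0\notin\mathcal B$.

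We claim that $\tilde f(V^+)\subset\mathcal B$. The endpoints of the first arc lie on $\partial\tilde f(\D)$, and the second arc lies in $\tilde g(\D^*)$. So $\Gamma$ meets $\tilde f(\D)$ only along the first arc. The winding number of $\Gamma$ is then constant on each of the connected sets $\tilde f(V^+)$ and $\tilde f(\D\setminus\overline{V^+})$. The two values differ by one, as one sees by crossing the circular piece. The second set contains $0$, where the winding number vanishes. So the winding number is non-zero on $\tilde f(V^+)$, and the claim follows. The same argument, with $\infty$ in place of $0$, gives $\tilde g(V^-)\subset\mathcal B$.

For $1-y<a<1$, the point $z=ax^+(t_0)$ lies in $V^+$, and $|f(z)-\eta(t_0)|\le Cy^\alpha$. Thus $|\tilde f(z)-f(z)|\le C\tau^{\alpha^2}$. As $t_0$ varies, these points cover $\{1-y<|z|<1\}$. The same holds for $g$ on $\{1<|z|<1+y\}$. Together with \eqref{e:closey}, this proves the theorem with $c=\alpha^3c_1/20$.
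\end{proof}

\subsection{H\"older continuity in $H^{-1/2}$: proof of Theorem \ref{T:holder}}

\begin{proof}[Proof of Theorem \ref{T:holder}]
By Theorem \ref{T:sle}, we may assume that $(f,g)$ is regular. Let $\sigma^\pm=\tilde\mu^\pm-\mu^\pm$, and take any $\lambda\in(0,1)$ with $\|\sigma^\pm\|_{H^{-1/2}}\le\lambda$. If there is no such $\lambda$, the claim follows from the boundedness of $\dd$. We estimate $W$ and $\omega_r$ in turn, dropping the superscripts.

Given an arc $A$ and $y\in(0,1)$, let $\phi=(1-d(\cdot,A)/y)_+$. Then $\sum|n||\hat\phi(n)|^2\le Cy^{-2}$, so $|\int\phi\,d\sigma|\le C\lambda/y$. By \eqref{e:frostman},
\[
\tilde\mu(A)\le\mu(A)+Cy^\alpha+C\lambda/y .
\]
We take $y=\lambda^{1/2}$ and apply this to $A$ and to its complement. This shows that the distribution functions of $\mu$ and $\tilde\mu$ differ by at most $C\lambda^{\alpha/2}$. Since $x_\mu$ is $\alpha$-H\"older, $W\le C\lambda^{\alpha^2/2}$.

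Next, $U_r^{\tilde\mu}$ is the convolution of $\tilde\mu$ with $k_r(\theta)=\log^+(r/|\theta|)$. This kernel is a positive superposition of the triangular kernels $(1-|\theta|/y)_+$, so Parseval's identity holds for the energy of any positive measure. For $n\ge1$, its Fourier coefficient is a constant multiple of $n^{-1}\int_0^{nr}u^{-1}\sin u\,du$, which lies in $[0,C/n]$. As $\hat\sigma(0)=0$, we get
\[
\omega_r(\tilde\mu)\le\int U_r^{\tilde\mu}\,d\tilde\mu\le2\int U_r^\mu\,d\mu+C\|\sigma\|_{H^{-1/2}}^2\le C(r^\alpha+\lambda^2).
\]
Theorem \ref{T:stability} with $r=\lambda^{\alpha^2/4}$ now bounds the distance by a constant times a power of $\lambda$. Taking the infimum over $\lambda$ finishes the proof.
\end{proof}

\begin{remark}\label{r:sharp}
The index $-1/2$ is optimal, and \eqref{D} cannot be omitted from Theorem \ref{T:main}. A circle homeomorphism is \emph{log-singular} if it maps the complement of some set of zero logarithmic capacity onto a set of zero capacity. Bishop \cite{Bis07} proved that such a homeomorphism has weldings, and that they can be chosen to approximate any prescribed admissible pair locally uniformly. On each arc of a fine partition of $\T$, replace $x^-\circ(x^+)^{-1}$ by a rescaled log-singular map with the same endpoint values. This produces measures $\mu_N^+$ converging to $\mu^+$ weakly, and hence in $H^{-a}$ for all $a>1/2$. Yet $(\mu_N^+,\mu^-,\Theta)$ has weldings that converge locally uniformly to the identity maps of $\D$ and $\D^*$.
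\end{remark}

\section{Convergence of random weldings}\label{s:random}

\begin{proof}[Proof of Theorem \ref{T:main}]
By Skorokhod's representation theorem, we may assume that the triples converge almost surely, say $(\mu_N^+,\mu_N^-,\Theta_N)\to(\mu^+,\mu^-,\Theta)$. On an extension of this probability space, we sample $(f_N,g_N)$ from its conditional law given the $N$th triple. By Theorem \ref{T:sle}, the welding $(f,g)$ of the limiting triple is almost surely regular.

The measures $\mu^\pm$ have no atoms and have full support. So the distribution functions and their inverses converge uniformly, and
\[
W_N:=\max_\pm\sup_td(x_N^\pm(t),x^\pm(t))\to0\qquad\text{almost surely}.
\]
Theorem \ref{T:stability} provides random constants $C,c\in(0,\infty)$, independent of $N$ and $r$, such that
\[
\dd\big((f_N,g_N),(f,g)\big)\le C\big(r+\omega_r(\mu_N^+)^{1/2}+\omega_r(\mu_N^-)^{1/2}+W_N/r\big)^c .
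\]
Letting $N\to\infty$ and then $r\to0$, and using \eqref{D}, we see that the left-hand side tends to $0$ in probability. Finally, $\sup_t|\eta_N(t)-\eta(t)|\le\sup_{\overline\D}|f_N-f|+CW_N^\alpha$.
\end{proof}

In applications we check \eqref{D} by means of the next lemma.

\begin{lemma}\label{l:criterion}
Let $\nu_N$ be non-zero finite random measures on $\T$ such that $1/\nu_N(\T)$ is tight. Suppose that for some $p\in(1,2]$ and $\vartheta,C>0$,
\[
\E\big(\nu_N(A)^p\big)\le C|A|^{1+\vartheta}\qquad\text{for all $N$ and all arcs $A$}.
\]
Then $\mu_N=\nu_N/\nu_N(\T)$ satisfies $\sup_N\E(\omega_r(\mu_N))\to0$ as $r\to0$.
\end{lemma}

\begin{proof}
For a dyadic arc $J$, let $3J$ be the union of $J$ and its two neighbours. Cutting the integral in \eqref{e:omega} into dyadic ranges, we see that $U_r^{\mu_N}(\xi)$ is at most the sum of $\mu_N(3J)$ over the dyadic arcs $J\ni\xi$ with $|J|\le2r$. As $0<p-1\le1$, we have $1\wedge U\le U^{p-1}$, and the function $U\mapsto U^{p-1}$ is subadditive. Therefore
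\begin{equation}\label{e:omegabound}
\omega_r(\mu_N)\le\nu_N(\T)^{-p}\sum_{|J|\le2r}\nu_N(3J)^p .
\end{equation}
The sum has expectation at most $Cr^\vartheta$. Since $\omega_r\le1$, for every $\lambda>0$ we obtain
\[
\E(\omega_r(\mu_N))\le\P(\nu_N(\T)<\lambda)+C\lambda^{-p}r^\vartheta .
\]
Now let $r\to0$ and then $\lambda\to0$.
\end{proof}

\begin{cor}\label{C:fourier}
Let $\gamma\in(0,2)$, let $\nu_N^\pm$ be two independent copies of the sequence \eqref{e:hN}, and let $\mu_N^\pm$ be their normalisations. Let $\Theta$ be independent and uniform. Then the weldings of $(\mu_N^+,\mu_N^-,\Theta)$, whose curves are real-analytic, converge almost surely and uniformly to the $\SLE_{\gamma^2}$ welding of the limiting measures.
\end{cor}

\begin{proof}
The welding homeomorphisms are analytic diffeomorphisms, so the weldings exist, are unique, and have analytic curves. Fix $1<p<\min(2,4/\gamma^2)$. By Doob's inequality and \eqref{e:moment},
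\[
\E\big(\sup_N\nu_N^\pm(A)^p\big)\le C|A|^{1+\vartheta}.
\]
So $\sum_J\sup_N\nu_N^\pm(3J)^p<\infty$ almost surely, where the sum is over all dyadic arcs. Also $\inf_N\nu_N^\pm(\T)>0$ almost surely. By \eqref{e:omegabound}, $\sup_N\omega_r(\mu_N^\pm)\to0$ almost surely as $r\to0$. Since $W_N\to0$ almost surely, Theorem \ref{T:stability} gives the result.
\end{proof}

\section{Welding of characteristic polynomials}\label{s:rmt}

Fix $\beta>0$ and $0<s<\sqrt{2\beta}$, and let $\gamma=s\sqrt{2/\beta}\in(0,2)$. In this section $\nu_N$ denotes the measure in Theorem \ref{T:cbegmc}. The moment bound that we need can be deduced from convergence in law alone, because $\nu_N$ is controlled by a martingale.

\begin{propn}\label{p:cbe}
For $1<p<4/\gamma^2$, every $N$ and every arc $A$,
\[
\E\big(\nu_N(A)^p\big)\le2^{sp}\,\E\big(\nu(A)^p\big).
\]
\end{propn}

\begin{proof}
We realise all the $\nu_N$ on one probability space by means of \eqref{e:KN}. Let $\mathcal F_k=\sigma(\mathsf a_0,\dots,\mathsf a_{k-1})$. The function $\Psi_k=z\Phi_k/\Phi_k^*$ is $\mathcal F_k$-measurable and has modulus one on $\T$, and $\Phi_{k+1}^*=\Phi_k^*(1-\mathsf a_k\Psi_k)$ by \eqref{e:szego}. By rotational invariance,
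\[
\E\big(|1-\mathsf a_k\Psi_k(\xi)|^s\mid\mathcal F_k\big)=\E\big(|1-\mathsf a_k|^s\big)\qquad\text{for every }\xi\in\T .
\]
Consequently the measures
\[
M_k(d\theta):=\frac{|\Phi_k^*(e^{i\theta})|^s}{\E(|\Phi_k^*(1)|^s)}\,\frac{d\theta}{2\pi}
\]
form a martingale with mean $d\theta/2\pi$. In the same way,
\[
\nu_N=\frac{|1-\mathsf u\Psi_{N-1}|^s}{\E(|1-\mathsf u|^s)}\,M_{N-1}.
\]
The denominator is at least $1$ by Jensen's inequality, since $\E(\log|1-\mathsf u|)=0$. Hence
\begin{equation}\label{e:domination}
\nu_N\le2^sM_{N-1},\qquad\E\big(\nu_N\mid\mathcal F_k\big)=M_k\quad\text{for }k<N .
\end{equation}

By Theorem \ref{T:cbegmc}, and since $\nu$ has no atoms, $\nu_N(A)$ converges in law to $\nu(A)$. These variables are non-negative and all have mean $|A|/2\pi$, so they are uniformly integrable. Let $\phi_K$ be the convex function equal to $x^p$ on $[0,K]$ and continued by its tangent line beyond $K$. It grows at most linearly. So Jensen's inequality and \eqref{e:domination} give, for every $k$,
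\[
\E\big(\phi_K(M_k(A))\big)\le\lim_{N\to\infty}\E\big(\phi_K(\nu_N(A))\big)=\E\big(\phi_K(\nu(A))\big)\le\E\big(\nu(A)^p\big).
\]
Letting $K\to\infty$, we get $\E(M_k(A)^p)\le\E(\nu(A)^p)$. The first part of \eqref{e:domination} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:rmt}]
The density of $\mu_N^\pm$ is comparable to $d(\cdot,\lambda_j)^s$ near each eigenvalue $\lambda_j$, and it is continuous and positive elsewhere. So these measures are doubling, and the welding homeomorphism is quasisymmetric. The classical welding theorem \cite{LV73} shows that the welding exists and is unique.

By Theorem \ref{T:cbegmc} and independence, $(\mu_N^+,\mu_N^-)$ converges in law to $(\mu^+,\mu^-)$, and $1/\nu_N(\T)$ is tight. Proposition \ref{p:cbe} and \eqref{e:moment} verify the hypothesis of Lemma \ref{l:criterion} for any $1<p<\min(2,4/\gamma^2)$. Thus \eqref{D} holds, and Theorem \ref{T:main} applies with $\kappa=\gamma^2=2s^2/\beta$.
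\end{proof}

\end{document}
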